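\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hl}{(-\Delta)^s}
\newcommand{\e}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\ov}{\overline}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The fractional Serrin problem in arbitrary bounded open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^N$, $N\ge1$, be a bounded open set, let $\delta$ be the distance to its complement, and let $0<s<1$. We prove that $\Omega$ is a ball whenever the problem
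\[
\left\{\begin{aligned}
\hl u&=f(u)&&\text{in }\Omega,\\
u&=0&&\text{in }\R^N\setminus\Omega,\\
u/\delta^s&=c&&\text{on }\partial\Omega
\end{aligned}\right.
\]
admits a solution $u\ge0$, $u\not\equiv0$, the last condition being understood as a limit. \emph{No regularity of $\partial\Omega$ is assumed.} If $\Omega$ is Lipschitz, it is enough to prescribe the limit along the normal at almost every boundary point. For $s\ge\frac12$ the nonlinearity may be any locally bounded Borel function. For $s<\frac12$ we show that this is false, and we assume a H\"older condition which all locally Lipschitz functions and all nonnegative powers satisfy. The proofs rest on an inequality for the midpoints of the chords of superlevel sets and on an analysis of the boundary layer.
\end{abstract}

\section{Introduction}

Serrin's theorem \cite{S71} says that the ball is the only bounded $C^2$ domain whose torsion function has constant normal derivative. His proof uses moving planes and needs the solution to be $C^2$ up to the boundary. How much of this regularity is necessary has been studied ever since. Boundary conditions imposed as uniform limits were treated by Garofalo and Lewis \cite{GL} and Vogel \cite{V}. Brock's continuous Steiner symmetrization \cite{B00} led to further results in \cite{BH,B15,CWZ}. Lipschitz domains, where the Neumann condition holds only almost everywhere, were settled by Figalli and Zhang \cite{FZ}; see also \cite{DR}.

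This paper concerns the same question for the fractional Laplacian
\[
\hl u(x)=P.V.\int_{\R^N}(u(x)-u(y))K(x-y)\,dy,\qquad K(z)=c_{N,s}|z|^{-N-2s},
\]
where $s\in(0,1)$ and $c_{N,s}$ is chosen so that the symbol is $|\xi|^{2s}$. Let $\Omega\subset\R^N$ be bounded and open, and put $\delta(x)=\dist(x,\R^N\setminus\Omega)$. We consider
\begin{equation}\label{P}
\left\{\begin{aligned}
\hl u&=f(u)&&\text{in }\Omega,\\
u&=0&&\text{in }\R^N\setminus\Omega,\\
u&\ge0,\quad u\not\equiv0.
\end{aligned}\right.
\end{equation}
A \emph{solution} is a function $u\in C(\R^N)$ satisfying \eqref{P}, the equation being understood in the sense of distributions.

Fall and Jarohs \cite{FJ}, extending a planar result for $s=\frac12$ in \cite{DGV}, proved that $\Omega$ is a ball if $u/\delta^s$ is constant on $\partial\Omega$. They assume that $\partial\Omega$ is $C^2$, that $f$ is locally Lipschitz, and that
\begin{equation}\label{C1}
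u/\delta^s\in C^1(\ov\Omega).
\end{equation}
Hypothesis \eqref{C1} appears in the corrected version of \cite{FJ}; see also \cite{DPTV}. It is needed where the critical hyperplane meets $\partial\Omega$ orthogonally. It has since been avoided in two special situations. Djitte and Minlend \cite{DM} treat convex $C^{1,1}$ sets with $f(t)=\lambda t^q$, $0\le q\le1$, and Deng \cite{D} treats $C^3$ domains with $f(t)=\lambda t^q$, $0<q<1$.

We remove both \eqref{C1} and every assumption on $\partial\Omega$. Our hypothesis on the nonlinearity is the following.
\begin{itemize}
\item[$(F)$] The function $f:[0,\infty)\to\R$ is Borel and bounded on bounded sets. If $s<\frac12$, there is in addition $\beta\in(1-2s,1]$ such that either $f\in C^{0,\beta}_{loc}([0,\infty))$, or $f\ge0$ and $\tau\mapsto f(e^\tau)$ is $\beta$-H\"older continuous on every half-line $(-\infty,T]$.
\end{itemize}
For every $s$, this includes all locally Lipschitz functions and all $f(t)=\lambda t^q$ with $\lambda>0$ and $q\ge0$.

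\begin{thm}\label{main}
Let $N\ge1$, $s\in(0,1)$, $c\ge0$, and let $f$ satisfy $(F)$. Let $\Omega\subset\R^N$ be any bounded open set and let $u$ be a solution of \eqref{P} with
\begin{equation}\label{BC}
\lim_{\Omega\ni x\to z}\frac{u(x)}{\delta(x)^s}=c\qquad\text{for every }z\in\partial\Omega.
\end{equation}
Then $\Omega$ is a ball, and $u$ is positive, radial and radially nonincreasing in $\Omega$.
\end{thm}

Our second result is the fractional counterpart of the theorem of Figalli and Zhang for Lipschitz sets. It uses the boundary condition of \cite{FJ}, but only almost everywhere, and so contains the main theorems of that paper. No bound on $u/\delta^s$ is assumed.

\begin{thm}\label{lip}
Let $N,s,c,f$ be as in Theorem \ref{main}. Let $\Omega$ be a bounded open set with Lipschitz boundary and inner unit normal $\nu$, and let $u$ be a solution of \eqref{P} with
\begin{equation}\label{BCae}
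\lim_{t\to0^+}\frac{u(z+t\nu(z))}{t^s}=c\qquad\text{for $\mathcal H^{N-1}$-almost every }z\in\partial\Omega.
\end{equation}
Then the conclusion of Theorem \ref{main} holds.
\end{thm}

Behind both theorems lies a result in which the boundary condition holds only in the mean. We write $\Omega_r=\{x\in\Omega:\delta(x)<r\}$.

\begin{thm}\label{mean}
Let $N,s,c,f$ be as in Theorem \ref{main}, let $\Omega$ be a bounded open set and let $u$ be a solution of \eqref{P}. Suppose that for some $p>2$
\begin{equation}\label{BCmean}
|\Omega_r|=O(r)\quad\text{and}\quad\int_{\Omega_r}\Big|\frac u{\delta^s}-c\Big|^p\,dx=o(r)\qquad\text{as }r\to0.
\end{equation}
Then the conclusion of Theorem \ref{main} holds.
\end{thm}

The threshold $s=\frac12$ in $(F)$ is sharp.

\begin{prop}\label{sharp}
Let $s<\frac12$. For every nonempty bounded open set $\Omega$ with smooth boundary there is a bounded Borel function $f$ such that \eqref{P} has a solution which is positive in $\Omega$ and satisfies \eqref{BC} with $c=1$.
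\end{prop}

\begin{rem}
Thus rigidity holds for all locally bounded Borel nonlinearities if and only if $s\ge\frac12$. For $s<\frac12$ we do not claim that the exponent $1-2s$ in $(F)$ is optimal, and we do not know whether continuity of $f$ suffices.
\end{rem}

We do not use moving planes. Instead we multiply the equation by $m\,\partial_1u$, where $m(x)$ is the midpoint of the chord of $\{u>u(x)\}$ which is parallel to $e_1$ and ends at $x$. This is an infinitesimal form of continuous Steiner symmetrization. The idea of splitting a nonlocal energy into interactions between pairs of intervals is taken from Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} and from Delgadino and Vaughan \cite{DV}, whose result is also the basis of \cite{DM}. In our setting $m$ is discontinuous and no shape derivative is available. We therefore truncate $u$ and estimate the contribution of the boundary layer directly. This proves Theorem \ref{mean}.

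For Theorem \ref{main} with $c>0$ we must show that \eqref{BC} forces $|\Omega_r|=O(r)$. We do so by a linearization in the spirit of the improvement of flatness for one-phase problems \cite{DS,DSS,RW1}, with compactness obtained as in Simon's proof of the Schauder estimates \cite{Si}. The linearized problem is the one studied in \cite{RW2}; we prove what we need about it. For Theorem \ref{lip} the difficulty is to bound $u/\delta^s$. The $L^2$ estimates on parallel surfaces obtained in \cite{CFR} for Lipschitz domains do not reach the exponent $p>2$. We get an $L^\infty$ bound from a barrier built on the $s$-th power of a classical harmonic function.

Section \ref{s:def} fixes the notation and collects interior estimates. Section \ref{s:mid} contains the midpoint inequality. Theorems \ref{mean}, \ref{main} and \ref{lip} are proved in Sections \ref{s:mean}, \ref{s:main} and \ref{s:lip}, and Proposition \ref{sharp} in the Appendix.

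\section{Definitions and Notation}\label{s:def}

We write $L=\hl$, $B_r=B_r(0)$, $t_+=\max\{t,0\}$ and
\[
\|w\|_*=\int_{\R^N}\frac{|w(y)|}{(1+|y|)^{N+2s}}\,dy.
\]
We fix an exponent $\gamma\in(s,\min\{1,2s\})$. Recall that $L(\ell_+^s)=0$ in $\{\ell>0\}$ for every affine function $\ell$, and that $L(r^2-|x|^2)_+^s$ is a positive constant in $B_r$.

We use the following standard estimates; see \cite{FR} and \cite[Section 2]{RS}. Let $M\ge0$, and let $w$ be continuous in $B_1$ with $\|w\|_*<\infty$. Then
\begin{align}
\|w\|_*&\le C\big(\inf\nolimits_{B_{3/4}}w+M\big)&&\text{if $w\ge0$ in $\R^N$ and $Lw\ge-M$ in $B_1$},\label{H}\\
\|w\|_{C^\gamma(B_{3/4})}&\le C(\|w\|_*+M)&&\text{if $|Lw|\le M$ in $B_1$}.\label{R}
\end{align}
We also use the interior Schauder estimate: if $a\in(0,1)$ and $a+2s$ is not an integer, then $\|w\|_*+\|Lw\|_{C^a(B_1)}$ controls the $C^{a+2s}$ norm of $w$ on smaller balls.

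From now on, except in the Appendix, $f$ satisfies $(F)$, $u$ solves \eqref{P}, $M=\sup_{[0,\max u]}|f|$ and $\Omega\subset B_R$. Constants may depend on $N,s,c,f,u$ and $\Omega$. We set
\[
A=u+\delta^{2s}.
\]

\begin{lemma}\label{interior}
Let $x\in\Omega$ and $t=\delta(x)$. Then
\begin{gather}
|u(y)-u(x)|\le CA(x)(|y-x|/t)^\gamma\qquad\text{for }y\in B_{t/2}(x),\label{holder}\\
t^{-N}\int_{B_{t/4}(x)}|\nabla u|^2\,dy\le CA(x)^2t^{-2}.\label{grad}
\end{gather}
If $s<\frac12$, then $u\in C^1(\Omega)$.
\end{lemma}

\begin{proof}
The function $w=u(x+t\,\cdot)/A(x)$ solves $Lw=g(w)$ in $B_1$, where $g(\tau)=t^{2s}f(A(x)\tau)/A(x)$. We have $w(0)\le1$ and $|g(w)|\le M$. So \eqref{H} and \eqref{R} bound $\|w\|_*$ and $\|w\|_{C^\gamma(B_{3/4})}$, which gives \eqref{holder}.

Let $s\ge\frac12$, and take $\zeta\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$. We have
\[
L(\zeta w)(y)=\zeta(y)Lw(y)+P.V.\int(\zeta(y)-\zeta(z))w(z)K(y-z)\,dz.
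\]
Since $\gamma>2s-1$, this is bounded by $C(1+|y|)^{-N-2s}$. By Plancherel's theorem, $\zeta w$ is bounded in $H^{2s}\subset H^1$.

Let $s<\frac12$. Then $g$ is $\beta$-H\"older on $w(B_{3/4})$, uniformly in $x$. This is clear under the first alternative in $(F)$. Under the second, \eqref{H} with $M=0$ gives
\[
\inf_{B_{3t/4}(x)}u\ge \frac{t^{2s}}C\int \frac{u(y)\,dy}{(t+|x-y|)^{N+2s}}\ge\frac{t^{2s}}C.
\]
Together with \eqref{H} and \eqref{R}, this yields $w\ge1/C$ on $B_{3/4}$, and the claim follows. The Schauder estimate now improves a local H\"older exponent $a<1$ of $w$ to any exponent below $2s+\beta a$. Since $2s+\beta>1$, finitely many steps give a bound in $C^1(B_{1/4})$.
\end{proof}

The next lemma identifies blow-up limits without any geometric assumption.

\begin{lemma}\label{blow}
Let $c>0$, let $\Omega^k$ be open sets, and put $\delta_k=\dist(\cdot,\R^N\setminus\Omega^k)$. Let $u_k\ge0$ be continuous with $\|u_k\|_*<\infty$. Suppose that
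\[
\delta_k(0)\to d\in(0,\infty),\qquad\|Lu_k\|_{L^\infty(\Omega^k)}\to0,\qquad u_k-c\delta_k^s\to0\ \text{ in }L^1_{loc}(\R^N).
\]
Then, along a subsequence and for some unit vector $\nu$, we have $\delta_k\to(d+x\cdot\nu)_+$ locally uniformly and $\|u_k-c(d+x\cdot\nu)_+^s\|_*\to0$. Moreover, $u_k$ is bounded in $C^\gamma$ near $0$.
\end{lemma}

\begin{proof}
Along a subsequence, $\delta_k$ converges locally uniformly to the distance $\delta_\infty$ from a closed set. Put $u_\infty=c\delta_\infty^s$. By \eqref{H}, $\|u_k\|_*$ is bounded, and the last assertion follows from \eqref{R}.

We may assume that $\|u_k-u_\infty\|_*\to\lambda\ge0$. The negative part of $u_k-u_\infty$ is dominated by $u_\infty$, so it tends to zero in $\|\cdot\|_*$. The positive part tends to zero in $L^1_{loc}$. For $\phi\in C_c^\infty(\{\delta_\infty>0\})$ we have $|y|^{N+2s}L\phi(y)\to-c_{N,s}\int\phi$ as $|y|\to\infty$. Hence
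\[
0=\lim_{k\to\infty}\int u_kL\phi=\int u_\infty L\phi-c_{N,s}\lambda\int\phi .
\]
So $Lu_\infty=c_{N,s}\lambda$ in $\{\delta_\infty>0\}$. In particular $\delta_\infty$ is smooth there, with $|\nabla\delta_\infty|=1$.

The integral curve of $\nabla\delta_\infty$ starting at $0$ has unit speed, and $\delta_\infty$ increases along it at unit rate. It therefore exists for all positive times. It is straight, because $\delta_\infty$ is $1$-Lipschitz. Thus $\delta_\infty(t\nu)=d+t$ for $t\ge0$, where $\nu=\nabla\delta_\infty(0)$. Letting $t\to\infty$ in $\delta_\infty(x)\ge d+t-|x-t\nu|$, we find $u_\infty\ge c(d+x\cdot\nu)_+^s$, with equality at $0$. Therefore
\[
0\le c_{N,s}\lambda=Lu_\infty(0)=-\int\big(u_\infty(y)-c(d+y\cdot\nu)_+^s\big)K(y)\,dy\le0 .
\]
So $\lambda=0$ and the integrand vanishes.
\end{proof}

\section{A midpoint inequality for superlevel sets}\label{s:mid}

In this section and the next we write $x=(x_1,x')$; if $N=1$, the variable $x'$ is absent. Let $v\ge0$ be continuous and vanish outside $B_R$. A \emph{chord} $I$ of $v$ consists of a point $x'_I$, a level $h>0$ and a component $(a_I,b_I)$ of $\{v(\cdot,x_I')>h\}$. We put $|I|=b_I-a_I$ and $m_I=(a_I+b_I)/2$. We define a measure $\mu_v$ on the set of chords by
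\[
\int\Phi\,d\mu_v=\int_{\R^{N-1}}\int_0^\infty\sum_{I\text{ at }(x',h)}\Phi(I)\,dh\,dx' .
\]
The layer cake formula then reads $\int vg\,dx=\int\int_{a_I}^{b_I}g(t,x'_I)\,dt\,d\mu_v(I)$. On $\{v>0\}$ we define the Borel function
\[
m(x)=\tfrac12\sup\{t<x_1:v(t,x')\le v(x)\}+\tfrac12\inf\{t>x_1:v(t,x')\le v(x)\},
\]
and we set $m=0$ elsewhere. Note that $|m|\le R$.

Assume also that $v\in H^1(\R^N)$. For almost every $x'$, the function $v(\cdot,x')$ is absolutely continuous. By the one-dimensional area formula, almost every level $h$ is attained by it at only finitely many points, and its derivative exists and is nonzero at each of them. Each of these points is an endpoint of exactly one chord $I$, and $m=m_I$ there. The area formula also shows that $\mu_v$ has total mass $\frac12\int|\partial_1v|$, and that
\begin{equation}\label{area}
\int g\,\partial_1v\,dx=\int\big(g(a_I,x'_I)-g(b_I,x'_I)\big)\,d\mu_v(I)
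\end{equation}
for bounded Borel functions $g$.

\begin{prop}[Midpoint inequality]\label{midpoint}
Let $v\in C(\R^N)\cap H^1(\R^N)$ be nonnegative, vanish outside $B_R$, and satisfy $Lv\in L^2(\R^N)$. Then, with $\kappa=\kappa(N,s,R)>0$,
\[
\frac\kappa2\iint|I|\,|J|\,(m_I-m_J)^2\,d\mu_v(I)\,d\mu_v(J)\le-\int m\,\partial_1v\,Lv\,dx .
\]
\end{prop}

\begin{proof}
For $\tau\in(0,1)$, let $K_\tau(z)=c_{N,s}(\tau^2+|z|^2)^{-(N+2s)/2}$ and $L_\tau v=\|K_\tau\|_{L^1}v-K_\tau*v$. The symbol of $L_\tau$ is nonnegative and increases to $|\xi|^{2s}$ as $\tau\downarrow0$. Hence $L_\tau v\to Lv$ in $L^2$, and it suffices to prove the inequality for $L_\tau$.

The function $v$ has the same value at both ends of a chord. So \eqref{area} and the layer cake formula give
\[
-\int m\,\partial_1v\,L_\tau v\,dx=\iint m_IF(I,J)\,d\mu_v\,d\mu_v=\frac12\iint(m_I-m_J)F(I,J)\,d\mu_v\,d\mu_v,
\]
where $F$ is the bounded antisymmetric function
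\[
F(I,J)=-\int_{a_I}^{b_I}\int_{a_J}^{b_J}\partial_1K_\tau(x_1-y_1,x'_I-x'_J)\,dy_1\,dx_1 .
\]
Write $-\partial_1K_\tau(z)=z_1k(z)$. The function $k$ is radial, and $k\ge\kappa>0$ on $B_{2R}$ with $\kappa$ independent of $\tau$. Let $P$ be the convolution of the characteristic functions of $(-|I|/2,|I|/2)$ and $(-|J|/2,|J|/2)$. It is even, nonincreasing on $(0,\infty)$, and has integral $|I||J|$. If $d=m_I-m_J\ge0$, then
\[
F(I,J)=\int_0^\infty t\,k(t,x_I'-x_J')\big(P(t-d)-P(t+d)\big)\,dt .
\]
The bracket is nonnegative, and it vanishes unless $(t,x_I'-x_J')\in B_{2R}$. Hence $F(I,J)\ge\kappa\int_\R tP(t-d)\,dt=\kappa d|I||J|$. The case $d<0$ follows by antisymmetry.
\end{proof}

In general $u$ itself does not satisfy the hypotheses of Proposition \ref{midpoint}, so we truncate it. Fix a smooth convex function $\Theta$ with $\Theta=0$ on $(-\infty,1]$, whose derivative $\theta$ is positive on $(1,\infty)$ and equals $1$ on $[2,\infty)$. For $\e>0$ put $\Theta_\e(t)=\e\Theta(t/\e)$ and
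\[
\cR_\e[w](x)=\int\Big(\Theta_\e(w(y))-\Theta_\e(w(x))-\Theta_\e'(w(x))(w(y)-w(x))\Big)K(x-y)\,dy .
\]
The bracket lies between $0$ and $C\min\{|w(y)-w(x)|^2/\e,\,|w(y)-w(x)|\}$.

Let $v_\e=\Theta_\e(u)$ and $\cR_\e=\cR_\e[u]$. Since $\gamma>s$, the function $\cR_\e$ is locally bounded in $\Omega$. Moreover,
\begin{equation}\label{chain}
Lv_\e=\theta(u/\e)f(u)-\cR_\e\qquad\text{in }\Omega .
\end{equation}
Indeed, $L\Theta_\e(w)=\Theta_\e'(w)Lw-\cR_\e[w]$ holds pointwise for mollifications $w$ of $u$, and we may pass to the limit by dominated convergence.

\begin{lemma}\label{Rbound}
On $\{u>\e\}$ we have $0\le\cR_\e\le C(\e\delta^{-2s}+\e/u)$.
\end{lemma}

\begin{proof}
Let $h=u(x)>\e$ and $t=\min\{\delta(x),h^{1/(2s)}\}$. Applying \eqref{H} and \eqref{R} to $u(x+t\,\cdot)/h$, we get
\[
|u(y)-h|\le Ch(|y-x|/t)^\gamma\ \text{ in }B_{t/2}(x),\qquad\int_{|y-x|>t/2}u(y)K(x-y)\,dy\le Cht^{-2s}.
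\]
If $h\le4\e$, we use the quadratic bound for the bracket in $B_{t/2}(x)$ and the linear bound outside. If $h>4\e$, the bracket is at most $2\e$. It also vanishes where $u(y)\ge2\e$, hence in $B_{t/C}(x)$. In both cases $\cR_\e(x)\le C\e t^{-2s}$.
\end{proof}

From now on $m$ denotes the midpoint function of $u$, and
\[
\mathcal J_\e=\int m\,\partial_1v_\e\,\cR_\e\,dx .
\]

\begin{cor}[Symmetry criterion]\label{crit}
Suppose that $\liminf_{\e\to0}\mathcal J_\e\le0$ in every orthonormal coordinate system. Then the conclusion of Theorem \ref{main} holds.
\end{cor}

\begin{proof}
The function $v_\e$ has compact support in $\Omega$. By \eqref{grad} and \eqref{chain}, it satisfies the hypotheses of Proposition \ref{midpoint}. Its chords at level $\Theta_\e(h)$ are those of $u$ at level $h>\e$. So its midpoint function is $m$ on $\{u>\e\}$, and $d\mu_{v_\e}=\theta(h/\e)\,d\mu_u$. By \eqref{area},
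\[
\int m\,\theta(u/\e)f(u)\,\partial_1v_\e\,dx=0.
\]
Hence the right-hand side in Proposition \ref{midpoint} equals $\mathcal J_\e$, and monotone convergence gives
\[
\iint|I||J|(m_I-m_J)^2\,d\mu_u\,d\mu_u=0 .
\]
So almost all chords have the same midpoint $\lambda$. For almost every $(x',h)$, the set $\{u(\cdot,x')>h\}$ is therefore empty or an interval centred at $\lambda$. It follows that $u$ is symmetric about $\{x_1=\lambda\}$ and nonincreasing in $|x_1-\lambda|$. This hyperplane contains the barycentre of $u$. The direction was arbitrary, so $u$ is radial and nonincreasing about its barycentre, and $\{u>0\}$ is an open ball $B\subset\Omega$.

If the open set $\Omega\setminus\ov B$ were nonempty, then $K*u=-Lu=-f(0)$ would be constant on it. This is impossible, since $\Delta K>0$ away from the origin. So $\Omega\subset\ov B$, and $\Omega=B$.
\end{proof}

\section{Proof of Theorem \ref{mean}}\label{s:mean}

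The idea is that near the boundary $\cR_\e$ is, to leading order, a function of $u$ alone.

If $c>0$, let $G(h)$ be the value of $\cR_1[c(x_N)_+^s]$ at the points where $cx_N^s=h>0$. The function $G$ is continuous. For $h\ge4$, the bracket in its definition is at most $2$ and vanishes where $c(y_N)_+^s\ge2$. Hence
\begin{equation}\label{G}
0\le G(h)\le Ch^{-2}\qquad\text{for }h\ge1 .
\end{equation}
If $c=0$, let $G=0$. We fix $\Lambda>1$ and put
\[
r=\e^{1/s},\qquad G_\e=\e^{-1}G(u/\e),\qquad W=\{r/\Lambda<\delta<2\Lambda r\}\cap\{u>\e\}.
\]
Below, $C$ is independent of $\Lambda$ and $\e$, while $C_\Lambda$ may depend on $\Lambda$. The symbol $o(\cdot)$ refers to $\e\to0$ with $\Lambda$ fixed. We need the following lemma, which is proved at the end of the section.

\begin{lemma}\label{profile}
We have $\|\e(\cR_\e-G_\e)\|_{L^2(W)}=o(r^{1/2})$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{mean}]
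\textbf{Step 1: estimates on shells.} Let $a=A/\delta^s$ and $S_t=\{t\le\delta<2t\}$. By \eqref{BCmean}, $\int_{\Omega_t}(1+a^p)\le Ct$ for all $t>0$. If $y\in S_t$ and $|x-y|<t/5$, then $t/2<\delta(x)<3t$ and $y\in B_{\delta(x)/4}(x)$. If also $u(y)>\e$, then $A(x)\ge\e/C$ by \eqref{holder}. Using \eqref{grad} and integrating over the centres $x$, we obtain
\begin{gather}
\int_{S_t}|\nabla u|^2\le Ct^{2s-2}\int_{\Omega_{3t}}a^2\le Ct^{2s-1},\label{shell1}\\
\int_{S_t\cap\{u>\e\}}|\nabla u|\le Ct^{s-1}\int_{\Omega_{3t}\cap\{Ca\ge(r/t)^s\}}a\le Ct^s\min\{1,(t/r)^{s(p-1)}\}.\label{shell2}
\end{gather}
Summing over dyadic $t$ shows that $\nabla u\in L^1(\Omega)$. Since $|\nabla v_\e|\le|\nabla u|1_{\{u>\e\}}$, dominated convergence gives
\begin{equation}\label{dom}
\int|\nabla v_\e|\,\frac\e u\,dx=o(1).
\end{equation}
By \eqref{shell2}, we also have $\int_{S_t}|\nabla v_\e|\e\delta^{-2s}\le C\min\{(r/t)^s,(t/r)^{s(p-2)}\}$. Put $Y=\{0<\delta\le r/\Lambda\}\cup\{\delta\ge\Lambda r\}$ and $\vartheta=s\min\{1,p-2\}>0$. Another dyadic summation gives
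\begin{equation}\label{Y}
\int_Y|\nabla v_\e|\,\e\delta^{-2s}\,dx\le C\Lambda^{-\vartheta}.
\end{equation}

\textbf{Step 2: replacing $\cR_\e$ by $G_\e$.} Let $\chi=\min\{1,(2-\delta/(\Lambda r))_+\}$. On $\{u>\e\}$ we have
\[
|\cR_\e-\chi G_\e|\le\cR_\e1_Y+G_\e1_{\{\delta\le r/\Lambda\}}+|\cR_\e-G_\e|1_W .
\]
We multiply by $|\nabla v_\e|$ and integrate. The first term is controlled by Lemma \ref{Rbound}, \eqref{dom} and \eqref{Y}. The second is controlled by \eqref{Y}, because $G_\e\le C/\e\le C\e\delta^{-2s}$ where $\delta\le r$. By \eqref{shell1} and Lemma \ref{profile}, the third contributes at most $C_\Lambda r^{s-1/2}\e^{-1}o(r^{1/2})=o(1)$. Thus
\begin{equation}\label{J}
\mathcal J_\e\le\int m\,\chi\,G_\e\,\partial_1v_\e\,dx+C\Lambda^{-\vartheta}+o(1).
\end{equation}

\textbf{Step 3: the main term.} The integral in \eqref{J} vanishes if $c=0$. Let $c>0$. By \eqref{area}, it equals $\int_1^\infty\theta(\tau)G(\tau)\Sigma(\e\tau)\,d\tau$, where
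\[
\Sigma(h)=\int_{\R^{N-1}}\sum_Im_I\big(\zeta(b_I,x')-\zeta(a_I,x')\big)\,dx',\qquad\zeta=1-\chi\ge0,
\]
and the sum runs over the chords of $u$ at $(x',h)$.

For almost every $(x',h)$ there are finitely many such chords. Number them $1,\dots,n$ from left to right. Omitting $x'$, we may rewrite the sum as
\[
-m_1\zeta(a_1)+\sum_{j<n}\big(m_j\zeta(b_j)-m_{j+1}\zeta(a_{j+1})\big)+m_n\zeta(b_n).
\]
Since $m_j<m_{j+1}$ and $\zeta\ge0$, the $j$-th bracket is at most
\[
m_j(\zeta(b_j)-\zeta(a_{j+1}))\le R\int_{b_j}^{a_{j+1}}|\partial_1\zeta|\,dx_1.
\]
Since $\zeta$ has compact support, the two outer terms are bounded in the same way by the integrals over $(-\infty,a_1)$ and $(b_n,\infty)$. On all these intervals $u\le h$. Hence
\[
\Sigma(h)\le R\int_{\{u\le h\}}|\nabla\zeta|\,dx\le\frac R{\Lambda r}\,\big|\{\Lambda r<\delta<2\Lambda r,\ u\le h\}\big| .
\]
The right-hand side is at most $C$ for all $h$. If $h\le c\Lambda^s\e/2$, then $u/\delta^s\le c/2$ on the last set. By \eqref{BCmean}, the right-hand side is then $o(1)$, uniformly in such $h$. By \eqref{G}, the integral in \eqref{J} is therefore at most $o(1)+C\Lambda^{-s}$.

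We have shown that $\limsup_{\e\to0}\mathcal J_\e\le C\Lambda^{-\vartheta}$ for every $\Lambda>1$. Corollary \ref{crit} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{profile}]
We have $|W|\le C_\Lambda r$. By Lemma \ref{Rbound} and \eqref{G}, $\e|\cR_\e-G_\e|\le C_\Lambda$ on $W$. It therefore suffices to show, for each $\eta>0$, that
\[
W_\eta=\{x\in W:\e|\cR_\e-G_\e|>\eta\}
\]
has measure $o(r)$. If $c=0$, this follows from \eqref{BCmean}, since $u/\delta^s\ge(2\Lambda)^{-s}$ on $W$.

Let $c>0$. We claim that there is $k$ such that
\begin{equation}\label{bad}
\int_{B_{kr}(x)}|u-c\delta^s|\,dy\ge\frac{r^{N+s}}k\qquad\text{whenever }r<1/k\text{ and }x\in W_\eta .
\end{equation}
Otherwise we find $r_k\to0$ and points $x_k$ violating \eqref{bad}. Along a subsequence, Lemma \ref{blow} applies to $u_k=r_k^{-s}u(x_k+r_k\,\cdot)$. By scaling,
\[
|\cR_1[u_k](0)-G(u_k(0))|>\eta.
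\]
But the convergence in $\|\cdot\|_*$ and the $C^\gamma$ bound near $0$ imply that both terms tend to $G(cd^s)$. This contradiction proves the claim.

Integrating \eqref{bad} over $W_\eta$ and using \eqref{BCmean}, we get
\[
|W_\eta|\,\frac{r^{N+s}}k\le|B_{kr}|\int_{\Omega_{(2\Lambda+k)r}}|u-c\delta^s|\,dy=o(r^{N+s+1}).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

Since $\partial\Omega$ is compact, \eqref{BC} says that $u/\delta^s\to c$ uniformly as $\delta\to0$. We treat the cases $c>0$ and $c=0$ separately.

\subsection*{The case $c>0$}

By Theorem \ref{mean}, we only have to show that $|\Omega_r|=O(r)$. For this we use the equation only through the bound $|Lu|\le M$, so we may normalize $c=1$.

Put $U=u^{1/s}$. For $z\in\partial\Omega$ and $r>0$, let $\omega(z,r)$ be the least $\omega\ge0$ for which there is a unit vector $\nu=\nu(z,r)$ with
\[
((x-z)\cdot\nu-\omega r)_+\le U(x)\le((x-z)\cdot\nu+\omega r)_+\qquad\text{in }B_r(z).
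\]
Since $U\le C\delta$, the function $\omega$ is bounded. As $u>0$ at points of $\Omega$ near $\partial\Omega$, for small $r$ we have
\begin{equation}\label{close}
|U(x)-(x-z)\cdot\nu(z,r)|\le\omega(z,r)\,r\qquad\text{in }\ov\Omega\cap B_r(z).
\end{equation}
If $B_{r'}(z')\subset B_r(z)$, then
\begin{equation}\label{normals}
|\nu(z,r)-\nu(z',r')|\le C(r/r')\big(\omega(z,r)+\omega(z',r')\big).
\end{equation}
Indeed, \eqref{normals} is trivial unless $(r/r')(\omega(z,r)+\omega(z',r'))$ is small. In that case $U>0$ on the ball of radius $r'/4$ about $z'+\frac{r'}2\nu(z',r')$, and we compare the two affine approximations of $U$ on this ball.

The key estimate is the following.

\begin{lemma}\label{decay}
Let $\alpha\in(0,s)$. Then $\omega(z,r)\le Cr^\alpha$ for all $z\in\partial\Omega$ and $r>0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} for $c>0$]
Let $z_0\in\partial\Omega$ and let $r_0$ be small. Take distinct points $z,z'\in\partial\Omega\cap B_{r_0/4}(z_0)$, and put $r=2|z-z'|$. Summing \eqref{normals} over dyadic scales and using Lemma \ref{decay}, we get $|\nu(z,r)-\nu(z_0,2r_0)|\le Cr_0^\alpha$. With \eqref{close} at $x=z'$, this yields
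\[
|(z'-z)\cdot\nu(z_0,2r_0)|\le Cr_0^\alpha|z'-z|\le\tfrac12|z'-z| .
\]
So $\partial\Omega$ is covered by finitely many bounded Lipschitz graphs (by finitely many points if $N=1$). Hence $|\Omega_r|=O(r)$.
\end{proof}

For the proof of Lemma \ref{decay} we need three auxiliary results.

\begin{lemma}\label{flat}
We have $\sup_{z\in\partial\Omega}\omega(z,r)\to0$ as $r\to0$. Consequently,
\begin{equation}\label{slope}
\limsup_{x\to z}\frac{u(x)}{|x-z|^s}=1\qquad\text{for every }z\in\partial\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{blow} applies to $r_k^{-s}u(x_k+r_k\,\cdot)$ whenever $r_k\to0$ and $\delta(x_k)/r_k\to d\in(0,\infty)$. Hence there is $t_0>0$ such that every $x\in\Omega_{t_0}$ has a point $x^+$ with $|x^+-x|=2\delta(x)$ and $2\delta(x)\le\delta(x^+)\le3\delta(x)$. Iterating this, we find:
\begin{equation}\label{cork}
\text{if $r\le t_0$ and $x\in\Omega_r$, there is $y$ with $|y-x|\le4r$ and $r\le\delta(y)\le3r$.}
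\end{equation}

Let $z_k\in\partial\Omega$ and $r_k\to0$. Put $\Omega^k=(\Omega-z_k)/r_k$, let $\delta_k$ be the distance to its complement, and let $U_k=U(z_k+r_k\,\cdot)/r_k$. Apply Lemma \ref{blow} at points given by \eqref{cork} with $r=r_k$. Along a subsequence, $\delta_k\to(x\cdot\nu+d)_+$ locally uniformly, for some unit vector $\nu$ and some $d\in\R$. The functions $U_k$ have the same limit.

Suppose that $x_k\in\Omega^k$ and $x_k\to x$ with $x\cdot\nu+d<0$. Then $\delta_k(x_k)\to0$. Applying \eqref{cork} with $r=\eta r_k$ gives points within distance $4\eta$ of $x_k$ at which $\delta_k\ge\eta$. This is impossible for small $\eta$. So every compact subset of $\{x\cdot\nu+d<0\}$ is eventually disjoint from $\Omega^k$. Since $0\in\partial\Omega^k$, we also get $d=0$. These facts give $\omega(z_k,r_k)\to0$.

Finally, \eqref{slope} follows from the first assertion and $\delta(x)\le|x-z|$.
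\end{proof}

The next computation follows the barrier estimates in \cite{RS17}. We use the elementary inequality
\begin{equation}\label{elem}
|a_+^s-b_+^s|\le|a-b|\,|b|^{s-1}\qquad(a,b\in\R,\ b\ne0).
\end{equation}

\begin{lemma}\label{barrier}
Let $\rho\in C^2(\R^N)$, and let $x$ satisfy $0<\rho(x)\le1$ and $\frac12\le|\nabla\rho(x)|\le2$. Let $\ell$ be the first order Taylor polynomial of $\rho$ at $x$, and suppose that
\[
|\rho(y)-\ell(y)|\le\kappa\min\{|y-x|^2,|y-x|\}\qquad\text{for all }y.
\]
Then $|L\rho_+^s(x)|\le C\kappa$. If $\kappa\le1$, then also
\[
\big|L\rho_+^{3s/2}(x)+c_s|\nabla\rho(x)|^{2s}\rho(x)^{-s/2}\big|\le C .
\]
Here $C$ and $c_s>0$ depend only on $N$ and $s$.
\end{lemma}

\begin{proof}
We have $\int_{B_t(x)}|\ell|^{s-1}\le Ct^{N+s-1}$. By \eqref{elem}, the annulus $t/2<|y-x|<t$ contributes at most $C\kappa\min\{t^{1-s},t^{-s}\}$ to $\int|\rho_+^s-\ell_+^s|K(x-y)\,dy$. This is summable over dyadic $t$, and $L\ell_+^s(x)=0$. The first claim follows.

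If $\kappa\le1$, then $|\rho_+^{3s/2}-\ell_+^{3s/2}|\le C(1+|y-x|)^{s/2}|\rho_+^s-\ell_+^s|$, and the corresponding sum still converges. By homogeneity, $L\ell_+^{3s/2}=-c_s|\nabla\ell|^{2s}\ell^{-s/2}$ in $\{\ell>0\}$. Here $c_s>0$, because $\ell_+^{3s/2}$ is a strictly convex function of $\ell_+^s$.
\end{proof}

\begin{lemma}\label{harm}
Let $\alpha\in(0,s)$. Let $h$ be continuous in $\{x_N>0\}$ with $|h(x)|\le C(1+|x|)^{1+\alpha}$, and let $w=x_N^{s-1}h$, extended by zero. If $Lw=0$ in $\{x_N>0\}$, then $\Delta h=0$ there.
\end{lemma}

\begin{proof}
For large $T$ let $b(y)=y_N-(1+|y|^2)/(2T)$. The set $\{b>0\}$ is a ball compactly contained in the half-space, where $w$ is smooth. The Poisson formula for this ball reads
\[
b(x)^{-s}w(x)=C_{N,s}\int_{\{b<0\}}|b(y)|^{-s}\,|x-y|^{-N}w(y)\,dy .
\]
We multiply by $x_N$ and use $\Delta_x(x_N|x-y|^{-N})=2Ny_N|x-y|^{-N-2}$. For fixed $x$ and large $T$, we obtain
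\[
\big|\Delta(x_Nb^{-s}w)(x)\big|\le C_x\int_{\{b<0<y_N\}}|b(y)|^{-s}y_N^s(1+|y|)^{\alpha-N-1}\,dy .
\]
Consider the part of this integral where $t/2\le1+|y|<t$, with $t\geq2$ dyadic.

If $t\le T/2$, then $y_N\le t^2/T$ and $\partial_Nb\ge\frac12$ there. So the integral of $|b|^{-s}y_N^s$ in $y_N$ is at most $Ct^2/T$, and this part contributes at most $Ct^\alpha/T$.

If $t>T/2$, then $\int_{B_t}|b|^{-s}\le Ct^N(t^2/T)^{-s}$, and this part contributes at most $CT^st^{\alpha-s-1}$.

The total is $O(T^{\alpha-1})$. Since $x_Nb^{-s}w\to h$ in $C^2$ near $x$ as $T\to\infty$, we get $\Delta h(x)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{decay}]
Suppose the lemma is false. Then the finite numbers
\[
M_k=\sup_{z\in\partial\Omega,\ r>0}\frac{\omega(z,r)}{r^\alpha+1/k}
\]
tend to infinity. Choose $z_k$ and $r_k$ with $\e_k:=\omega(z_k,r_k)\ge\frac12M_k(r_k^\alpha+1/k)$. Since $\omega$ is bounded, $r_k\to0$. Hence $\e_k\to0$ by Lemma \ref{flat}. Also $r_k^\alpha=o(\e_k)$.

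Define $\Omega^k$ and $U_k$ as in the proof of Lemma \ref{flat}, and put $u_k=U_k^s$. Let $\omega_k$ and $\nu_k$ be the corresponding rescaled quantities, and rotate so that $\nu_k(0,1)=e_N$. Then
\begin{equation}\label{scaled}
\|Lu_k\|_{L^\infty(\Omega^k)}\le Mr_k^s=o(\e_k),\qquad\omega_k(0,1)=\e_k,\qquad\omega_k(z,t)\le2\e_k\max\{1,t^\alpha\}
\end{equation}
for all $z\in\partial\Omega^k$ and $t>0$. On any fixed ball, $\Omega^k$ coincides with $\{U_k>0\}$ for large $k$.

\textbf{Step 1: compactness.} By \eqref{normals} and \eqref{scaled}, $|\nu_k(0,t)-e_N|\le C\e_kt^\alpha$ for $t\ge1$. With $E(x)=C(1+|x|)^{1+\alpha}$, we get
\begin{equation}\label{trap}
(x_N-\e_kE)_+\le U_k\le(x_N+\e_kE)_+\qquad\text{in }\R^N .
\end{equation}
In the same way, $|\nu_k(z,t)-e_N|\le C_T\e_k(1+|\log t|)$ for $z\in\partial\Omega^k\cap B_T$ and $t\le1$. Define $h_k=(U_k-x_N)/\e_k$ on $\ov{\Omega^k}$. For such $z$ and $t$, \eqref{close} gives
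\begin{equation}\label{equi}
|h_k(x)-h_k(z)|\le C_T\,t(1+|\log t|)\qquad\text{for }x\in\ov{\Omega^k}\cap B_t(z).
\end{equation}

Let $w_k=(u_k-(x_N)_+^s)/\e_k$. By \eqref{elem} and \eqref{trap}, $|w_k|\le E|x_N|^{s-1}$. This majorant has finite norm $\|\cdot\|_*$, because $\alpha<s$. Moreover $Lw_k\to0$ locally uniformly in $\{x_N>0\}$, and $w_k$ eventually vanishes at each point of $\{x_N<0\}$. By \eqref{R}, a subsequence of $w_k$ converges locally uniformly in $\{x_N>0\}$, and hence in $\|\cdot\|_*$. Its limit $w$ satisfies $Lw=0$ in $\{x_N>0\}$.

It follows that $h_k\to h:=x_N^{1-s}w/s$ locally uniformly in $\{x_N>0\}$. By Lemma \ref{harm}, $h$ is harmonic. By \eqref{trap}, every point of $\{x_N=0\}$ is a limit of points of $\partial\Omega^k$. So \eqref{equi} shows that $h$ extends continuously to $\{x_N\ge0\}$, and that
\begin{equation}\label{conv}
h_k(x_k)\to h(x)\qquad\text{whenever }x_k\in\ov{\Omega^k},\ x_k\to x .
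\end{equation}
In particular $h(0)=0$.

\textbf{Step 2: the Neumann condition.} Let $\sigma=\pm1$ and $\phi\in C_c^\infty(\R^N)$. We claim that if $\sigma(h-\phi)$ has a local minimum, relative to $\{x_N\ge0\}$, at a point $x_0\in\{x_N=0\}$, then $\sigma\partial_N\phi(x_0)\le0$.

Suppose that $\sigma\partial_N\phi(x_0)>0$. Near $x_0$, replace $\phi$ by $\phi-\sigma(\kappa x_N+|x-x_0|^2)$, with $\kappa>0$ so small that this inequality persists. Then, for a small closed coordinate cube $Q$ centred at $x_0$, the function $\sigma(h-\phi)-x_N^{1+s/2}/s$ has a strict minimum over $Q\cap\{x_N\ge0\}$ at $x_0$.

Let $\Gamma_k(t)=t_+^s+\sigma\e_kt_+^{3s/2}$, which is increasing on $[0,1]$. On $Q$ define $V_k\in[0,1]$ by $\Gamma_k(V_k)=u_k$. Then
\[
U_k=V_k+\frac{\sigma\e_k}sV_k^{1+s/2}+O(\e_k^2).
\]
By \eqref{conv}, the function $\sigma((V_k-x_N)/\e_k-\phi)$ attains its minimum over $Q\cap\ov{\Omega^k}$ at points $x_k\to x_0$. Denote the minimum by $\sigma t_k$; the sequence $t_k$ is bounded. Put
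\[
\rho_k=x_N+\e_k(\phi+t_k),\qquad W_k=\sigma\big(u_k-\Gamma_k(\rho_k)\big).
\]
Then $\rho_k(x_k)=V_k(x_k)$ and $W_k(x_k)=0$, and $W_k\ge0$ on $Q\cap\ov{\Omega^k}$.

In fact $W_k\ge0$ on all of $Q$. For $\sigma=-1$ this is clear. Let $\sigma=1$ and $y\in Q\setminus\ov{\Omega^k}$. The top face of $Q$ lies in $\Omega^k$. So the ray from $y$ in the direction $e_N$ meets $\partial\Omega^k$ inside $Q$, at a point where $\rho_k\le V_k=0$. Since $\partial_N\rho_k>0$, we get $\rho_k(y)<0$ and $W_k(y)=0$.

\textbf{Case 1: $x_k\in\partial\Omega^k$.} Here $\rho_k(x_k)=0$, so
\[
\limsup_{x\to x_k}\frac{\Gamma_k(\rho_k(x))}{|x-x_k|^s}=|\nabla\rho_k(x_k)|^s.
\]
From $W_k\ge0$ and \eqref{slope} we get $\sigma(|\nabla\rho_k(x_k)|-1)\le0$. But $|\nabla\rho_k(x_k)|=1+\e_k\partial_N\phi(x_0)+o(\e_k)$. This is a contradiction for large $k$.

\textbf{Case 2: $x_k\in\Omega^k$.} Here $0<\rho_k(x_k)\to0$. By Step 1 and \eqref{elem}, $\|W_k\|_*\le C\e_k$. So $|L(W_k1_{\R^N\setminus Q})|\le C\e_k$ near $x_0$. For large $k$, Lemma \ref{barrier} and \eqref{scaled} give
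\[
L(W_k1_Q)\ge\e_k\big(c_s|\nabla\rho_k|^{2s}\rho_k^{-s/2}-C\big)>0
\]
in a small ball about $x_k$. But $W_k1_Q$ is nonnegative and vanishes at $x_k$, so \eqref{H} with $M=0$ forces it to vanish identically. This is again a contradiction, and the claim is proved.

\textbf{Step 3: conclusion.} Extend $h$ evenly across $\{x_N=0\}$. Let $B$ be a ball centred on this hyperplane, and let $\tilde h$ be harmonic in $B$ with $\tilde h=h$ on $\partial B$. Then $\tilde h$ is even, so $\partial_N\tilde h=0$ on $B\cap\{x_N=0\}$. Let $\kappa>0$ and $\sigma=\pm1$. By Step 2, the minimum of $\sigma(h-\tilde h)-\kappa x_N$ over the closed upper half of $B$ is not attained on $B\cap\{x_N=0\}$. By the maximum principle it is attained on $\partial B$. Letting $\kappa\to0$ gives $h=\tilde h$.

So $h$ is an even entire harmonic function of subquadratic growth, with $h(0)=0$. Hence $h(x)=\xi\cdot x$ for some $\xi\perp e_N$. Put $\nu_k'=(e_N+\e_k\xi)/|e_N+\e_k\xi|$. Since $|e_N+\e_k\xi|=1+O(\e_k^2)$, \eqref{conv} gives
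\[
\sup_{\ov{\Omega^k}\cap\ov{B_2}}|U_k-x\cdot\nu_k'|=o(\e_k).
\]
If $x\in B_1\setminus\ov{\Omega^k}$, the ray from $x$ in the direction $e_N$ meets $\partial\Omega^k$ inside $B_2$. So $x\cdot\nu_k'\le o(\e_k)$, uniformly in such $x$. Altogether $\omega_k(0,1)=o(\e_k)$, which contradicts \eqref{scaled}.
\end{proof}

\subsection*{The case $c=0$}

Here we do not estimate $|\Omega_r|$. We show instead that $u$ solves an obstacle problem, and we use a translation argument known from that theory; compare \cite{Sil}.

\begin{proof}[Proof of Theorem \ref{main} for $c=0$]
Put $f_0=\lim_{\eta\to0}\inf_{[0,\eta]}f$. We first show that
\begin{equation}\label{obst}
K*u\le-f_0\qquad\text{in }\R^N\setminus\Omega .
\end{equation}
Let $\zeta\in C_c(\Omega)$ with $0\le\zeta\le1$ and $\zeta u\not\equiv0$. Off $\supp\zeta$, the function $V=K*(\zeta u)$ is smooth, positive and subharmonic, and it tends to $0$ at infinity.

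Suppose that $V(z)>-f_0$ for some $z\in\partial\Omega$. Then $L(u-\zeta u)=f(u)+V\ge\eta>0$ in the part of $\Omega$ near $z$. Take $x\in\Omega$ close to $z$. By comparison in $B_{\delta(x)}(x)$, the function $u(y)$ dominates a positive multiple of $(\delta(x)^2-|y-x|^2)_+^s$. This contradicts $u=o(\delta^s)$ along a radius ending on $\partial\Omega$.

So $V\le-f_0$ on $\partial\Omega$, and in particular $f_0<0$. By the classical maximum principle, $V\le-f_0$ in $\R^N\setminus\Omega$. Letting $\zeta\uparrow1$ proves \eqref{obst}.

Using \eqref{obst} at a boundary point nearest to $x$, we get $\|u(x+\delta(x)\,\cdot)\|_*\le C\delta(x)^{2s}$. So $u\le C\delta^{2s}$ by \eqref{R}. Lemma \ref{Rbound} now gives
\[
|\mathcal J_\e|\le C\int_{\{u>\e\}}|\nabla u|\,\frac\e u\,dx .
\]
By dominated convergence and Corollary \ref{crit}, it suffices to prove that $\nabla u\in L^1(\Omega)$. For $s\ge\frac12$ this follows from \eqref{grad} and a covering argument, since $A/\delta\le C\delta^{2s-1}\le C$.

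Let $s<\frac12$. Since $f_0<0$, the first alternative in $(F)$ holds, and $f_0=f(0)$. By \eqref{holder} and $u\le C\delta^{2s}$, we have $u\in C^\gamma(\R^N)$. Suppose that $u\in C^a(\R^N)$ for some $a\in(0,1)$. Take $\phi\in C_c^\infty(\R^N)$ equal to $1$ on $B_{R+2}$, and let $\psi$ be the Riesz potential with $L\psi=\phi f(u)$. Then $\psi$ vanishes at infinity, and $\psi\in C^b(\R^N)$ for all $b<2s+\beta a$. We claim that
\begin{equation}\label{transl}
u(x+y)-u(x)\le2\|\psi(\cdot+y)-\psi\|_{L^\infty}\qquad\text{for }x\in\R^N,\ |y|\le1 .
\end{equation}

Put $w=u-\psi$. Pointwise, $Lw=0$ in $\Omega$. By \eqref{obst}, $Lw=-K*u-f(0)\ge0$ at every point of $B_{R+2}\setminus\Omega$, the defining integral being absolutely convergent. If \eqref{transl} fails, then $D=w(\cdot+y)-w$ attains at some point $x$ a maximum larger than $\|\psi(\cdot+y)-\psi\|_{L^\infty}$. There $u(x+y)>u(x)\ge0$, so $x+y\in\Omega$ and $LD(x)=-Lw(x)\le0$. This is impossible at a positive maximum of a function vanishing at infinity, and \eqref{transl} follows.

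By \eqref{transl}, $u\in C^{0,b}(\R^N)$ for all $b\le1$ with $b<2s+\beta a$. Since $2s+\beta>1$, finitely many steps show that $u$ is Lipschitz.
\end{proof}

\section{Proof of Theorem \ref{lip}}\label{s:lip}

For $N=1$, condition \eqref{BCae} is the same as \eqref{BC}. So we assume $N\ge2$. We need the following barrier, whose proof is given after that of the theorem.

\begin{lemma}\label{power}
Let $D\subset B_1$ be open and let $B=\ov{B_\varrho}\subset D$. Let $H:\R^N\to[0,1]$ be continuous, equal to $1$ on $B$, harmonic in $D\setminus B$ and zero outside $D$. Then there is $\Lambda=\Lambda(N,s,\varrho)>0$ such that
\[
L(H^s+\Lambda1_B)\le-1\qquad\text{in }\{H>0\}\setminus B .
\]
\end{lemma}

We also use Dahlberg's theorem \cite{Da}, which is classical for $N=2$. It states that in a bounded Lipschitz domain, harmonic measure with pole $x$ is absolutely continuous with respect to surface measure. Its density at almost every $z$ is $\lim_{t\to0^+}\mathcal G(z+t\nu(z))/t$, where $\mathcal G$ is the Green function of $-\Delta$ with pole $x$.

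\begin{proof}[Proof of Theorem \ref{lip}]
We cover $\partial\Omega$ by finitely many charts in which $\Omega$ is given by $\{y_N>\phi(y')\}$. Here $y=(y',y_N)$, and $\phi$ has Lipschitz constant at most $\ell$.

\textbf{Step 1: $u\le C\delta^s$.} Let $x\in\Omega$ with $r=\delta(x)$ small. In a chart around $x$ put
\[
D=\{y:|y'-x'|<r,\ \phi(y')<y_N<x_N+(\ell+1)r\},\qquad B=\ov{B_{r/2}(x)} .
\]
Then $B_r(x)\subset D\subset\Omega\cap B_{C_0r}(x)$, with $C_0$ independent of $x$. Let $H$ be the continuous function which equals $1$ on $B$, is harmonic in $D\setminus B$ and vanishes outside $D$. Let $\mathcal G$ be the Green function of $D$ with pole $x$. By the maximum principle, $\mathcal G\le Cr^{2-N}H$ in $D\setminus B$.

The bottom face of $D$ lies in $\partial\Omega$ and has area at most $Cr^{N-1}$. By the exterior cone condition and Harnack's inequality, its harmonic measure at $x$ is at least $1/C$. By Dahlberg's theorem, there is therefore a set of positive surface measure of points $z\in\partial\Omega$ at which
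\begin{equation}\label{Hslope}
\liminf_{t\to0^+}\frac{H(z+t\nu(z))}t\ge\frac1{Cr}.
\end{equation}

We apply Lemma \ref{power}, rescaled by $C_0r$, and put $\kappa=\min_Bu/(1+\Lambda)$. Then $u\ge\kappa(H^s+\Lambda1_B)$ outside $\{H>0\}\setminus B$. If $\kappa\ge M(C_0r)^{2s}$, the comparison principle gives $u\ge\kappa H^s$ everywhere. At a point where both \eqref{BCae} and \eqref{Hslope} hold, we then get $c\ge\kappa(Cr)^{-s}$. So $\kappa\le Cr^s$ in either case. By \eqref{H} and \eqref{R}, $u(x)\le C(\kappa+r^{2s})\le Cr^s$.

\textbf{Step 2: convergence in the mean.} Fix a chart. By the theorems of Egorov and Lusin, almost all of the graph is covered by countably many compact sets $E$ on which $\nu$ is continuous and the limit \eqref{BCae} is uniform. Let $z$ be a density point of such a set $E$ at which $\phi$ is differentiable.

Put $x=z+te_N$ and $\tau=te_N\cdot\nu(z)$, so that $\delta(x)=\tau+o(t)$ as $t\to0^+$. The point $x-\tau\nu(z)$ lies on the tangent plane at $z$, at distance at most $t$ from $z$. So it is within $o(t)$ of some $z_t\in E$, and $|x-z_t-\tau\nu(z_t)|=o(t)$. By \eqref{holder} and Step 1,
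\[
u(x)=u(z_t+\tau\nu(z_t))+o(t^s)=c\,\delta(x)^s+o(t^s).
\]
Thus $(u/\delta^s)(z+te_N)\to c$ for almost every $z$. Since $u/\delta^s$ is bounded, Fubini's theorem and dominated convergence give \eqref{BCmean} for every $p$. Theorem \ref{mean} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{power}]
We use the extension of Caffarelli and Silvestre \cite{CS}. Write $X=(x,y)\in\R^N\times(0,\infty)$, and identify $z\in\R^N$ with $(z,0)$. For bounded $g$, put
\[
\ov g(X)=p_{N,s}\int y^{2s}|X-z|^{-N-2s}g(z)\,dz,
\]
where $p_{N,s}$ is chosen so that $\ov1=1$. Then $\mathcal A\ov g=0$, where $\mathcal A=\Delta_X+\frac{1-2s}y\partial_y$. If $g$ is smooth near $x$, then $Lg(x)$ is a positive multiple of $\lim_{y\to0}y^{-2s}(g(x)-\ov g(x,y))$.

We compare $\ov{H^s}$ with the function
\[
\Phi(X)=\max_{z\in\R^N}\Big(\frac{H(z)\,y^2}{|X-z|^2}\Big)^s ,
\]
whose form is suggested by Epstein's envelopes of horospheres \cite{E}. It is continuous up to $\{y=0\}$, with $\Phi(x,y)\ge\Phi(x,0)=H(x)^s$.

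If $|X|\le2$ and $z\in B$, the set $B\cap B_{|X-z|}(z)$ has measure at least $|X-z|^N/C$. So we can choose $\Lambda=\Lambda(N,s,\varrho)$ with
\begin{equation}\label{Lam}
\Lambda\ov{1_B}(X)\ge\max\big\{y^{2s},\,(y/|X-z|)^{2s}\big\}\qquad\text{for }|X|\le2,\ z\in B .
\end{equation}
Put $g=H^s+\Lambda1_B$. We claim that $\Phi\le\ov g$ for $|X|\le2$. The claim gives $\ov g(x,y)\ge g(x)$ for $x\in\{H>0\}\setminus B$ and small $y$, so $Lg(x)\le0$. Since $L1_B\le-1/C$ in $B_1\setminus B$, the lemma then follows by increasing $\Lambda$.

To prove the claim, note that $\Phi\le y^{2s}\le\ov g$ where $|X|=2$, and that $\limsup(\Phi-\ov g)\le0$ at $\{y=0\}$. If the claim fails, then for small $\eta>0$ the function $\Phi-\ov g+\eta(|x|^2-4)$ has a positive maximum at an interior point $X_0=(x_0,y_0)$ of the half-ball. Let $z_0$ realize the maximum defining $\Phi(X_0)$. Then $H(z_0)>0$, and $z_0\notin B$ by \eqref{Lam}. So $H$ is positive and harmonic near $z_0$.

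Write $X_0-z_0=de$ with $d>0$ and $|e|=1$, and put $k=y_0/d$. Let $\pi$ be the orthogonal projection onto $\R^N$, so that $|\pi e|^2=1-k^2$. The maximality of $z_0$ gives $\nabla H(z_0)/H(z_0)=-2\pi e/d$. Define
\[
P=\pi(I-2e\otimes e),\qquad z(X)=z_0+P(X-X_0),\qquad V(X)=\log\frac{H(z(X))\,y^2}{|X-z(X)|^2}.
\]
Then $e^{sV}\le\Phi$ near $X_0$, with equality at $X_0$. Since $PP^T=\pi$, the function $H(z(X))$ is harmonic in $X$.

Put $Q=I-P$. From $\operatorname{tr}P=N-2(1-k^2)$ and $Q^Te=ke_{N+1}+2(1-k^2)e$, we get
\[
\operatorname{tr}(Q^TQ)=5-4k^2,\qquad|Q^Te|^2=4-3k^2 .
\]
At $X_0$ we therefore have $\nabla V=2e_{N+1}/y_0-2e/d$ and
\[
d^2\Delta V=-4(1-k^2)-\frac2{k^2}-2(5-4k^2)+4(4-3k^2)=2-\frac2{k^2}.
\]
It follows that
\[
|\nabla V|^2=\frac{2\,\partial_yV}y=-2\Delta V=\frac4{d^2}\Big(\frac1{k^2}-1\Big)\qquad\text{at }X_0 .
\]
Hence
\[
\mathcal Ae^{sV}=se^{sV}\Big(\Delta V+s|\nabla V|^2+(1-2s)\frac{\partial_yV}y\Big)=0\qquad\text{at }X_0.
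\]
So the smooth function $e^{sV}-\ov g+\eta|x|^2$ has a local maximum at $X_0$, while $\mathcal A$ applied to it equals $2N\eta>0$ there. This contradiction proves the claim.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{sharp}]
The idea is to make $u$ injective on a set of full measure, so that $Lu$ is automatically a function of $u$.

Let $\rho$ be a smooth function with $\Omega=\{\rho>0\}$, which equals the signed distance near $\partial\Omega$ and is constant near infinity. Put $u_0=\rho_+^s$. By Lemma \ref{barrier}, $Lu_0$ is bounded in $\Omega$; it is also continuous there.

Fix $a\in(2s,1)$, and let $\mathcal X$ be the closure of $C_c^\infty(\Omega)$ in $C^a(\R^N)$. For $\phi\in\mathcal X$, the function $L\phi$ is bounded and continuous, and $|\phi|\le\|\phi\|_{C^a}\delta^a$. So if $\|\phi\|_{C^a}$ is small, then $u=u_0+\phi$ is positive in $\Omega$ and satisfies \eqref{BC} with $c=1$.

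Let $\mathcal U_k$ be the set of all $\phi\in\mathcal X$ with the following property. There are finitely many compact subsets of $\Omega$, of diameter less than $1/k$, whose union has measure greater than $|\Omega|-2^{-k}$ and whose images under $u_0+\phi$ are pairwise disjoint. The set $\mathcal U_k$ is clearly open.

To see that it is dense, let $\phi\in C_c^\infty(\Omega)$ and $w=u_0+\phi$. Take $\zeta\in C_c^\infty(\Omega)$ equal to $1$ on an open set $\Omega'$ with $|\Omega\setminus\Omega'|<2^{-k-1}$. For small $\eta>0$, let $q:\R\to\R$ be the continuous function which equals $j$ on $[j,j+1-\eta]$ for each $j\in\mathbb Z$ and is affine in between. Put
\[
\Psi_n(x)=\tfrac1n\big(q(nx_1),\dots,q(nx_N)\big),\qquad\phi_n=\zeta\,(w\circ\Psi_n-w).
\]
For large $n$, the functions $\phi_n$ are uniformly Lipschitz and compactly supported in $\Omega$, and $\|\phi_n\|_{L^\infty}\le C/n$. So $\phi_n\in\mathcal X$ and $\phi_n\to0$ in $\mathcal X$. The function $w+\phi_n$ is constant on each cube $\frac1n(j+[0,1-\eta]^N)$, $j\in\mathbb Z^N$, contained in $\Omega'$. For small $\eta$ and large $n$, these cubes have total measure greater than $|\Omega|-2^{-k}$. Adding arbitrarily small smooth bumps makes the constants distinct. Hence $\mathcal U_k$ is dense.

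By Baire's theorem there is $\phi\in\bigcap_k\mathcal U_k$ of arbitrarily small norm. Put $u=u_0+\phi$. Let $E_k$ be the union of the compact sets in the definition of $\mathcal U_k$, and let $E=\bigcup_j\bigcap_{k\ge j}E_k$. The set $E$ is $\sigma$-compact and has full measure in $\Omega$, and $u$ is injective on it. Define $f=(Lu)\circ(u|_E)^{-1}$ on $u(E)$, and $f=0$ elsewhere. On each compact subset of $E$, the map $u$ is a homeomorphism onto its image. So $f$ is Borel. It is bounded, and $Lu=f(u)$ almost everywhere in $\Omega$.
\end{proof}

\end{document}
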